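\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\tM}{\widetilde M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Totally geodesic hypersurfaces in variable curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed smooth manifold of dimension at least three which has negative curvature, or just an Anosov geodesic flow, and contains infinitely many closed totally geodesic hypersurfaces is an arithmetic hyperbolic manifold. The same argument applies to complex hypersurfaces in K\"ahler manifolds of complex dimension at least three, and to pinched manifolds of finite volume and bounded geometry.
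\end{abstract}
\maketitle

\section{Curvature invariant hyperplanes}\label{sec:criterion}

Let $\F$ be $\R$ or $\C$, put $q=\dim_\R\F$, and fix $m\ge2$. Throughout, $(M,g)$ is a connected $C^\infty$ Riemannian manifold of real dimension $q(m+1)$, assumed K\"ahler when $\F=\C$. Hyperplanes, hypersurfaces and orthonormal frames are taken over $\F$. The Euclidean or Hermitian product is $\la\ ,\ \ra$, linear in the first variable. \emph{Constant curvature} means constant sectional curvature if $\F=\R$, and constant holomorphic sectional curvature if $\F=\C$. The sign of the curvature tensor $R$ is such that Jacobi's equation reads $f''+R(f,v)v=0$.

A hyperplane $P\subset T_pM$ is \emph{invariant} if $R(P,P)P\subset P$. The tangent spaces of a totally geodesic hypersurface are invariant. If $P$ is invariant and $N=P^\perp$, the symmetries of $R$ give $R(P,P)N\subset N$ and $R(N,P)P\subset N$. The hyperplanes near $P$ are the graphs of maps $a\in\Hom_\F(P,N)$, and the linearization at $P$ of the condition of invariance is
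\begin{equation}\label{eq:lin}
a\bigl(R(X,Y)Z\bigr)=R(aX,Y)Z+R(X,aY)Z+R(X,Y)aZ\qquad(X,Y,Z\in P).
\end{equation}

\begin{propos}\label{prop:criterion}
Let $p\in M$, and let $\xi\mapsto P_\xi$ be a continuous injection of the sphere $S^{qm-1}$ into the set of invariant hyperplanes in $T_pM$. If $\F=\R$, assume that $P_\xi$ has a unit normal $\nu_\xi$ depending continuously on $\xi$. Then $M$ has constant curvature at $p$.
\end{propos}

\begin{lemma}\label{lem:algebra}
Let $P$ be invariant. Suppose that \eqref{eq:lin} holds on a real subspace of $\Hom_\F(P,N)$, which is the whole space if $\F=\R$ and has real codimension at most one if $\F=\C$. Then there is a tensor $R_0$ of constant curvature such that
\[
g\bigl(R(X_1,X_2)X_3,X_4\bigr)=g\bigl(R_0(X_1,X_2)X_3,X_4\bigr)
\]
whenever at most two of the $X_i$ lie in $N$ and the others lie in $P$. In particular, for some $\kappa\in\R$,
\begin{equation}\label{eq:kappa}
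R(f,X)Y=\kappa\la Y,X\ra f\qquad(f\in N,\ X,Y\in P).
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be a unit normal, and write $aX=\la X,w\ra\nu$ with $w\in P$.

If $\F=\R$, then $R(X,Y)\nu=0$, and $R(\nu,Y)Z=h(Y,Z)\nu$ for a symmetric form $h$. Equation \eqref{eq:lin} becomes
\[
\la R(X,Y)Z,w\ra=\la X,w\ra h(Y,Z)-\la Y,w\ra h(X,Z).
\]
Putting $Z=w=X$ shows that every $X$ is an eigenvector of $h$. So $h$ is scalar, and the lemma follows.

If $\F=\C$, write $\cR(X,Y,Z,U)=R_{X\bar YZ\bar U}$. This form is linear and symmetric in $X,Z$, and antilinear and symmetric in $Y,U$. Invariance of $P$ says that $\cR(X,Y,Z,\nu)=0$ for $X,Y,Z\in P$. The graph of $\varepsilon a$ has normal $\nu-\varepsilon w$, so \eqref{eq:lin} becomes
\[
\cR(X,Y,Z,w)=\la X,w\ra h(Z,Y)+\la Z,w\ra h(X,Y)+\la w,Y\ra B(X,Z),
\]
where $h(X,Y)=\cR(X,Y,\nu,\nu)$ and $B(X,Z)=\cR(X,\nu,Z,\nu)$. Since $m\ge2$, the admissible $w$ contain a complex line. The last term is linear in $w$ and the others are antilinear, so $B=0$. The identity then extends to the complex span of the admissible $w$, which is $P$. Take $Z=X$ and use the symmetry in $Y,w$ to get $\la X,w\ra h(X,Y)=\la X,Y\ra h(X,w)$. With $w=X$ this shows that $h=c\la\ ,\ \ra$ for a constant $c$. All the components in question therefore agree with those of the constant curvature form $c(\la X,Y\ra\la Z,U\ra+\la X,U\ra\la Z,Y\ra)$.
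\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Let $\F=\R$. The curvature operator on $\Lambda^2T_pM$ preserves $\Lambda^2P_\xi$, hence also its orthogonal complement $\nu_\xi\wedge T_pM$. Intersecting two such complements, we see that $\nu_\xi\wedge\nu_{\xi'}$ is an eigenvector whenever $\xi\ne\xi'$. The space of unordered pairs of distinct points of $S^{m-1}$ is connected, so the eigenvalue does not depend on the pair. It remains to see that the $\nu_\xi$ span $T_pM$. If they did not, $\xi\mapsto\nu_\xi$ would inject $S^{m-1}$ into a sphere of the same dimension. It would then be onto and take two opposite values, whereas the $P_\xi$ are distinct.

Let $\F=\C$. The invariant hyperplanes form a real algebraic set containing a topological sphere of dimension $2m-1$. So this set contains a smooth manifold $\mathcal C$ of dimension $2m-1$. At each $P\in\mathcal C$, equation \eqref{eq:lin} holds on the real hyperplane $T_P\mathcal C$. By Lemma~\ref{lem:algebra}, the holomorphic sectional curvature is constant on $P$. Any two hyperplanes share a line, so the constant is independent of $P$. Now $T_P\mathcal C$ contains a complex line $\C a$. If $X\in P$ and $aX\ne0$, the projection
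\[
\{(P',X'):P'\in\mathcal C,\ X'\in P'\}\to T_pM
\]
is a submersion at $(P,X)$. Thus the holomorphic sectional curvature is constant on an open set. Being a rational function, it is constant.
\end{proof}

The main results, Theorems~\ref{thm:main} and~\ref{thm:arith}, are stated in \S\ref{sec:finite}. In \S\ref{sec:leaves} we use a limit of periodic orbits to produce, at every point, the family of hyperplanes required by Proposition~\ref{prop:criterion}.

\section{Finiteness of totally geodesic hypersurfaces}\label{sec:finite}

From now on we assume one of the following.
\begin{enumerate}
\item[(a)] $M$ is closed and its geodesic flow is Anosov. This holds when $M$ is closed and negatively curved.
\item[(b)] $M$ is complete of finite volume, its sectional curvature lies between two negative constants, and each covariant derivative of $R$ is bounded.
\end{enumerate}
A \emph{periodic hypersurface} is a complete, connected, immersed, totally geodesic hypersurface of finite volume. Two of them are identified if they have the same image. In case (a) they are compact. Recall that $\dim_\F M=m+1\ge3$.

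\begin{thm}\label{thm:main}
If $M$ contains infinitely many periodic hypersurfaces, then, after scaling the metric, $M$ is a quotient of the hyperbolic space $\F\mathbb H^{m+1}$.
\end{thm}

For example, the manifolds of Gromov and Thurston \cite{GT} have only finitely many closed totally geodesic hypersurfaces in \emph{every} smooth negatively curved metric. The same holds for complex hypersurfaces and K\"ahler metrics on the threefold of Deraux \cite{De}.

\begin{thm}\label{thm:arith}
Suppose that $M$ contains distinct periodic hypersurfaces $V_1,V_2,\dots$. Then $M$ is homothetic to an arithmetic real or complex hyperbolic manifold. After scaling, $V_n$ converges to $\F\mathbb H^m$ in the sense of Benjamini and Schramm.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main} we may assume that $M$ is real or complex hyperbolic. Such a manifold of finite volume is arithmetic if it contains infinitely many maximal totally geodesic submanifolds of finite volume and dimension at least two \cite{BFMS,BFMS2}. Hypersurfaces are maximal. The convergence is the theorem of Mohammadi and Rafi on hypersurfaces in hyperbolic manifolds \cite[\S2]{MR}.
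\end{proof}

For locally symmetric $M$, arithmeticity is due to Margulis and Mohammadi \cite{MM} for closed hyperbolic three-manifolds, and to Bader, Fisher, Miller and Stover \cite{BFMS,BFMS2} in general; see also Baldi and Ullmo \cite{BU} for ball quotients. These works and \cite{MR} rely on homogeneous dynamics, such as the theorem of Mozes and Shah \cite{MS}, and so need the symmetric metric from the start.

The closest earlier result is that of Filip, Fisher and Lowe \cite{FFL}. They proved Theorem~\ref{thm:main} for $\F=\R$ when $M$ is closed, negatively curved and \emph{real analytic}. They conjectured that analyticity can be dropped, and that a corresponding statement holds in every codimension. Theorem~\ref{thm:main} proves the conjecture for hypersurfaces. We know of no earlier proof for smooth metrics, or of the K\"ahler statement. We do not prove the conjecture in arbitrary codimension, we do not treat curves in K\"ahler surfaces, and we obtain no explicit bound on the number of hypersurfaces.

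As in \cite{MR}, we take a limit of periodic measures and study its typical points. As in \cite{FFL}, we work with the closed set of all hyperplanes tangent to totally geodesic hypersurfaces. A topological argument shows that a typical hypersurface in the limit has as many infinitesimal deformations as possible, and is therefore hyperbolic. This gives an action of ${\rm SO}(m,1)^\circ$ or ${\rm SU}(m,1)$ on the limit, though not on the frame bundle of $M$. The shearing argument of Ratner \cite{Ra} and Margulis \cite{Ma}, applied to a nonlinear equation, then turns infinitesimal deformations into actual families. The idea that many totally geodesic hypersurfaces force constant curvature goes back to Beltrami, to Cartan's axiom of planes \cite{Ca}, and to Yano and Mogi \cite{YM} in the K\"ahler case.

\section{The space of leaves}\label{sec:leaves}

Let $\tM$ be the universal cover of $M$. We use the following standard facts; see \cite{Kl,Eb,Kn} for case (a) and \cite{HI,Eb2} for case (b).
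\begin{enumerate}
\item[(G1)] Each $\exp_x$ is a diffeomorphism, and it extends to a homeomorphism from the radial compactification of $T_x\tM$ onto $\tM\cup\partial\tM$. Two distinct points of $\tM\cup\partial\tM$ are joined by a unique geodesic. Two rays with the same endpoint converge to each other after a shift of parameter.
\item[(G2)] The Jacobi fields perpendicular to a geodesic are the direct sum of a stable and an unstable space, which depend continuously on the geodesic. Stable fields and their derivatives decay at a uniform exponential rate in forward time, and unstable ones in backward time. A stable field is determined by its value at any one point, and this value can be any perpendicular vector.
\item[(G3)] Every orbit of $\pi_1(M)$ in $\tM$ accumulates at every point of $\partial\tM$.
\end{enumerate}

A \emph{leaf} is a complete connected totally geodesic hypersurface $L\subset\tM$. We have $L=\exp_x(T_xL)$ for each $x\in L$. The boundary $\partial L$ is a sphere of dimension $qm-1$, and $L$ contains the geodesic through any two points of $L\cup\partial L$. The hyperplanes tangent to leaves form a closed set. A leaf is \emph{isolated} if it is not a limit of other leaves.

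\subsection{Jets}\label{sec:jets}
Let $L$ be a leaf with normal bundle $N$. Put
\[
J=N\oplus\Hom_\F(TL,N),\qquad |(f,a)|^2=|f|^2+|a|^2 .
\]
For $j=(f,a)\in J_x$, let $P(j)$ be the hyperplane at $\exp_xf$ obtained from the graph of $a$ by parallel transport along $s\mapsto\exp_x(sf)$.

Fix $r_0>0$, small in terms of the bounds on $R$ and its derivatives. The normal exponential map of $L$ is then a diffeomorphism onto the $2r_0$-neighborhood of $L$. Moreover, a leaf $L'$ is tangent to $P(j)$ for at most one $j\in J_x$ with $|j|\le r_0$. Both statements are local, because leaves are convex. When this $j$ exists, we call it the \emph{jet} of $L'$ at $x$.

Let $x(t)$ be a unit speed geodesic in $L$ with velocity $v$, and let $j\in J_{x(0)}$ be small. Move $P(j)$ by parallel transport along the curve which is tangent to the moving hyperplane and projects to $x(t)$. This defines an ordinary differential equation for $j(t)\in J_{x(t)}$, with $0$ as a solution. If one value of a solution is a jet of a leaf $L'$, then so are the others, as long as $|j(t)|\le r_0$.

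We expand this equation at $j=0$. Transported back to $x(t)$, the velocity of $\exp_{x(t)}f(t)$ is $v+\nabla_vf$ up to second order. If $Y$ is a parallel field tangent to $L$, the covariant derivative of the transport of $Y+aY$ is the normal vector $(\nabla_va)Y+R(f,v)Y$ up to second order. So, with the connection
\[
D_v(f,a)=\bigl(\nabla_vf-a(v),\ \nabla_va+R(f,v)\bigr)
\]
on $J$, the equation reads
\begin{equation}\label{eq:ode}
D_vj=Q(v,j),\quad Q(v,0)=0,\quad |Q(v,j)-Q(v,j')|\le C(|j|+|j'|)\,|j-j'| .
\end{equation}
The constant $C$ is independent of $L$. Indeed, the coefficients are built from Jacobi fields and parallel transport along the short segment $\exp_x(sf)$, and the derivatives of $R$ are bounded.

Let $W=W(L)$ be the real vector space of $D$-parallel sections of $J$ over $L$. Evaluation embeds $W$ in each fiber $J_x$. If $(f,a)\in W$, then $a=\nabla f$, so $f$ is holomorphic when $\F=\C$. Limits of parallel sections are parallel, so $\dim W(L)$ is upper semicontinuous in $L$.

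\begin{lemma}\label{lem:nonzero}
If $L$ is not isolated, then $W(L)\ne0$.
\end{lemma}

\begin{proof}
Let $L_n\to L$ with $L_n\neq L$, and fix $x\in L$. The jets $j_n$ of $L_n$ satisfy $0\neq j_n(x)\to0$. By \eqref{eq:ode} and Gronwall's inequality, the sections $j_n/|j_n(x)|$ are bounded on any given ball for large $n$, and their $D$-derivatives tend to zero there. A subsequence converges to a nonzero parallel section.
\end{proof}

Let $v\in T_xL$ be a unit vector. If $(f,a)$ is $D$-parallel along the geodesic of $v$, then $f$ is a Jacobi field with values in $N$ and $f'=a(v)$. The sections with $f\equiv0$ have $\nabla$-parallel $a$, so their norm is constant. Jacobi's equation respects the splitting $TL\oplus N$, so by (G2) the stable fields with values in $N$ form a space of real dimension $q$. Each is the first component of a unique $D$-parallel section which decays, given in a $\nabla$-parallel frame by $a(t)=\int_t^\infty R(f,v)\,ds$. We obtain a continuous splitting
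\[
J_x=J^s(v)\oplus J^0(v)\oplus J^u(v),\qquad J^u(v)=J^s(-v),
\]
where $J^0(v)=\{(0,a):a(v)=0\}$. Under $D$-parallel transport along the geodesic, the three summands are respectively contracted exponentially, moved isometrically and expanded exponentially. The projection $J^s(v)\to N_x$ is an isomorphism.

\subsection{Typical leaves are hyperbolic}\label{sec:typical}
Assume from now on that $M$ contains distinct periodic hypersurfaces $V_1,V_2,\dots$. Let $\cF$ be the space of orthonormal frames $y=(\nu,v_1,\dots,v_m)$ of $M$ such that the span of $v_1,\dots,v_m$ lifts to a tangent space of a leaf. We use the same letter for a frame and for a lift of it.

The flow $g_t$ on $\cF$ is parallel transport along the geodesic of $v_1$. The compact group $K_0$ of changes of frame preserving the line $\F\nu$ also acts. We write both actions on the right. The frames adapted to $V_n$ carry a probability measure $\mu_n$ invariant under $g_t$ and $K_0$.

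The measures $\mu_n$ are tight. This needs proof only in case (b), where $M$ is the union of a compact set and finitely many cusps. Let $\beta\ge0$ be the depth in the cusps. It is minus a Busemann function, so it has bounded Hessian, $|\nabla\beta|=1$, and ${\rm Hess}\,\beta\le-c_0(g-d\beta\otimes d\beta)$ for some $c_0>0$. Hence the Laplacian of $\beta$ on $V_n$ is at most $-c_0$. Put $\psi=\min(\beta/T,1)$ in the cusps and $\psi=0$ elsewhere. The vector field $\psi\nabla(\beta|_{V_n})$ is bounded, and its divergence is bounded and at most $1/T-c_0\psi$. As $V_n$ is complete of finite volume, the divergence has integral zero. Therefore $\mu_n\{\beta\ge T\}\le1/(c_0T)$.

Let $\mu$ be a limit of a subsequence of $\mu_n$. It is a probability measure on $\cF$, invariant under $g_t$ and $K_0$. A leaf covers at most one of the $V_n$, so the leaf of a frame in the support of $\mu$ is never isolated.

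\begin{propos}\label{prop:full}
For $\mu$-almost every frame, the leaf $L$ satisfies $W(L)=J_x$ for all $x\in L$. The conclusion of Lemma~\ref{lem:algebra} holds at every tangent space of $L$, and $\kappa$ is a negative constant on $L$.
\end{propos}

\begin{proof}
The spaces $W$ form a measurable subbundle of $J$ which is invariant under $D$-parallel transport. Apply the theorem of Oseledets to it. Its Lyapunov subspaces with negative, zero and positive exponents lie in $J^s$, $J^0$ and $J^u$ respectively. So, for almost every frame and $v=v_1$,
\begin{equation}\label{eq:split}
W=(W\cap J^s(v))\oplus(W\cap J^0(v))\oplus(W\cap J^u(v)).
\end{equation}
The frames $ykg_tk'$, with $k,k'\in K_0$, run over the frames of the leaf of $y$ in polar coordinates. By invariance of $\mu$ and Fubini's theorem, almost every frame has a leaf $L$ on which \eqref{eq:split} holds for almost every unit tangent vector $v$. Fix such a leaf which is not isolated. Then $W\ne0$ by Lemma~\ref{lem:nonzero}.

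For $\xi\in\partial L$, let $W_\xi$ be the space of sections in $W$ which tend to zero along a ray ending at $\xi$. It does not depend on the ray, because two such rays stay a bounded distance apart. If $v$ points to $\xi$, then $W_\xi=W\cap J^s(v)$. Thus $\dim W_\xi\le q$, and this dimension is upper semicontinuous. Considering the geodesic from $\xi'$ to $\xi$, we get
\begin{equation}\label{eq:disjoint}
W_\xi\cap W_{\xi'}=0\qquad(\xi\ne\xi').
\end{equation}

Let $\sigma$ be the minimum of $\dim W_\xi$. It is attained on an open set $O\subset\partial L$, on which $W_\xi$ varies continuously. The unit vectors whose geodesics have both endpoints in $O$ form a nonempty open set $\mathcal O$. For a unit vector $v\in T_xL$, the map
\[
\pi_v:W\to N_x\oplus N_x,\qquad (f,a)\mapsto(f(x),a(v))
\]
has kernel $W\cap J^0(v)$. By \eqref{eq:split}, its rank is $2\sigma$ for almost every $v\in\mathcal O$, and hence at most $2\sigma$ for every $v\in\mathcal O$. If $\sigma=0$, this gives $W=0$. So $\sigma\ge1$.

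We claim that $\sigma=q$. Otherwise $\F=\C$ and $\sigma=1$. Suppose first that evaluation $W\to N_x$ is onto at the base point $x$ of some vector of $\mathcal O$. Then each $(f,a)\in W$ with $f(x)=0$ has $a(v)=0$ for an open set of $v\in T_xL$, and so vanishes. Thus $\dim W=2$. If there is no such $x$, the holomorphic sections $f$ coming from $W$ are pointwise proportional over $\R$ on an open set. Their ratios are then constant, and $\dim W=1$. In both cases \eqref{eq:disjoint} gives a continuous injection of $O$, which has dimension $2m-1\ge3$, into a real projective space of dimension at most one. This is impossible, and the claim follows.

Fix $x\in L$. We now know that $J^s(v)\subset W$ for every unit vector $v\in T_xL$. The pairs $(v,w)$ with $w\in J^s(v)$ and $|w|=1$ form a manifold homeomorphic to $S^{qm-1}\times S^{q-1}$. It is closed, has dimension $q(m+1)-2\geq 1$, and is not a sphere. By \eqref{eq:disjoint}, it injects continuously into the unit sphere of $W$. By invariance of domain, that sphere has larger dimension. Hence $\dim W\ge q(m+1)=\dim J_x$, that is, $W=J_x$.

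Finally, let $(f,a)\in W$. The Ricci identity applied to $\nabla_Ya=-R(f,Y)$ gives
\begin{multline*}
a\bigl(R(X,Y)Z\bigr)-R(aX,Y)Z-R(X,aY)Z-R(X,Y)aZ\\
=(\nabla_XR)(f,Y)Z-(\nabla_YR)(f,X)Z
\end{multline*}
for $X,Y,Z$ tangent to $L$. The value of $(f,a)$ at a point is arbitrary. Taking $f=0$ there, we get \eqref{eq:lin} for all $a$, so Lemma~\ref{lem:algebra} applies. Taking $a=0$ and using \eqref{eq:kappa}, we get $(X\kappa)\la Z,Y\ra=(Y\kappa)\la Z,X\ra$. With $Y=Z\neq0$ orthogonal to $X$, this gives $X\kappa=0$. The constant $\kappa$ is negative by (G2).
\end{proof}

The function $\kappa$ is invariant under $g_t$ and $K_0$. We condition $\mu$ on a typical value of it, and scale the metric so that $\kappa=-1$. By Proposition~\ref{prop:full}, each leaf in the support of the conditional measure, with its normal bundle and the connections $\nabla$ and $D$, is then isomorphic to $\F\mathbb H^m\subset\F\mathbb H^{m+1}$. Here the sectional curvature is $-1$ if $\F=\R$, and the holomorphic sectional curvature is $-4$ if $\F=\C$.

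Such an isomorphism identifies the frames of the leaf with the stabilizer of $\F\mathbb H^m$ in the group of isometries, holomorphic if $\F=\C$. The identification is unique up to left multiplication. So
\[
H={\rm SO}(m,1)^\circ\quad(\F=\R),\qquad H={\rm SU}(m,1)\quad(\F=\C)
\]
acts continuously on the right on these frames. It is generated by $g_t$ and its maximal compact subgroup $K\subset K_0$, so it preserves the conditional measure. Let $\lambda$ be a typical $H$-ergodic component and $\cY$ its support. No leaf of $\cY$ is isolated.

We record some formulas on a leaf of $\cY$. The connection is
\[
D_v(f,a)=\bigl(\nabla_vf-a(v),\ \nabla_va-\la\cdot,v\ra f\bigr).
\]
Along a unit speed geodesic, a parallel section has $f(t)=f(0)\cosh t+a(v)\sinh t$, and $a$ is $\nabla$-parallel on $(\F v)^\perp$. Write $|w|_x$ for the norm at $x$ of $w\in W$. Then
\begin{equation}\label{eq:growth}
|w|_{x'}\le e^{\,{\rm dist}(x,x')}|w|_x .
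\end{equation}

For $y\in\cY$, let $\xi(y)$ be the forward endpoint of $v_1$. Let $\Pi$ be the real hyperbolic plane of curvature $-1$ tangent to the real span of $v_1,v_2$. The bundle $N$ is flat along $\Pi$, and we trivialize it by $\nu$. Let $u_s\in H$ be the horocycle flow of $\Pi$ centered at $\xi(y)$. In the hyperboloid model of $\Pi$ defined by $y$, the base point of $yu_sg_t$ is
\begin{equation}\label{eq:point}
(p_0,p_1,p_2)=\bigl(\cosh t+\tfrac12s^2e^{-t},\ \sinh t+\tfrac12s^2e^{-t},\ se^{-t}\bigr).
\end{equation}
If a parallel section has the value $(f,a)$ at the base point of $y$, its $N$-component at \eqref{eq:point} is
\begin{equation}\label{eq:value}
p_0f+p_1a(v_1)+p_2a(v_2).
\end{equation}

For $z\in\F$, let $w_z(y)\in W$ be the section with the value $(z\nu,-\la\cdot,v_1\ra z\nu)$ at the base point of $y$. These sections are the elements of $W_{\xi(y)}$, and \eqref{eq:value} gives
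\begin{equation}\label{eq:equiv}
w_z(yu_s)=w_z(y),\qquad w_{e^{-t}z}(yg_t)=w_z(y).
\end{equation}

\subsection{Parallel leaves}\label{sec:parallel}
Let $L$ be a leaf of $\cY$. As $D$ is flat on $L$, we regard jets as elements of $W$. Let $\gamma$ be a ray in $L$ ending at $\xi$, and abbreviate $|\cdot|_{\gamma(t)}$ to $|\cdot|_t$. A leaf $L'$ is \emph{parallel to $L$ at $\xi$} if it has a jet $j(t)$ at $\gamma(t)$ for all large $t$, and $|j(t)|_t=O(e^{-t})$.

In that case \eqref{eq:ode} and \eqref{eq:growth} show that $j(t)$ converges to some $w\in W$, and that $|j(t)-w|_t=O(e^{-2t})$. In particular $w\in W_\xi$. We call $w$ the \emph{displacement} of $L'$.

Neither notion depends on $\gamma$. Indeed, another ray to $\xi$ stays at bounded distance. By \eqref{eq:ode}, the jets of $L'$ at corresponding points of the two rays differ by $O(e^{-2t})$ in the norm $|\cdot|_t$, hence by $O(e^{-t})$ in the norm $|\cdot|_0$.

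\begin{lemma}\label{lem:stable}
There are $r>0$ and jets $\Psi(y,z)$ at the base point of $y$, depending continuously on $y\in\cY$ and $z\in\F$ with $|z|\le r$, which have the following properties.
\begin{enumerate}
\item The map $z\mapsto\Psi(y,z)-w_z(y)$ vanishes at $0$ and is $\frac12$-Lipschitz.
\item A leaf is parallel to the leaf of $y$ at $\xi(y)$ with displacement $w_z(y)$ if and only if it is tangent to $P(\Psi(y,z))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be the ray of $y$. On continuous paths $j:[0,\infty)\to W$, use the norm $\|j\|=\sup e^t|j(t)|_t$. The constant path $w_z=w_z(y)$ has norm $\sqrt2|z|$. Consider the equation
\[
j(t)=w_z-\int_t^\infty Q(\gamma'(s),j(s))\,ds .
\]
By \eqref{eq:ode} and \eqref{eq:growth}, on the ball $\|j\|\le2r$ the integral term has norm at most $4Cr^2$ and Lipschitz constant at most $4Cr$. So, for small $r$, the equation has a unique solution in this ball, which depends continuously on $(y,z)$. Let $\Psi(y,z)$ be its value at $0$. Decreasing $r$ gives (1).

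The solution satisfies \eqref{eq:ode} and converges to $w_z$. So a leaf tangent to $P(\Psi(y,z))$ is parallel with displacement $w_z$. Conversely, the jets of a parallel leaf with displacement $w_z$ satisfy the integral equation for large $t$. By uniqueness for the frame $yg_{t_0}$, with $t_0$ large, they agree with our solution for $t\ge t_0$. Following \eqref{eq:ode} backwards, they agree with it at $t=0$.
\end{proof}

By \eqref{eq:equiv}, any displacement has the form $w_z(y)$ with $|z|\le r$ for a frame $y$ far enough along the ray. Hence a parallel leaf is determined by its displacement, and only $L$ has displacement zero. Put
\[
E(y)=\{z\in\F:\ w_z(y)\text{ is the displacement of a leaf parallel at }\xi(y)\}.
\]

\begin{propos}\label{prop:shear}
If $\F=\C$, then $E(y)=\C$ for all $y\in\cY$. If $\F=\R$, then one of the half-lines $[0,\infty)$ and $(-\infty,0]$ is contained in $E(y)$ for all $y\in\cY$.
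\end{propos}

\begin{proof}
By \eqref{eq:equiv}, we have $E(yu_s)=E(y)$ and $E(yg_t)=e^{-t}E(y)$. Together with Lemma~\ref{lem:stable}, the second relation shows that $\{(y,z):z\in E(y)\}$ is closed.

For a compact set $B\subset\F$, the set of $y$ with $E(y)\cap B\ne\emptyset$ is therefore closed and $u_s$-invariant. By Moore's theorem \cite{Mo}, an unbounded one-parameter subgroup is ergodic in any ergodic probability preserving action of a connected simple Lie group with finite center. So this set has $\lambda$-measure $0$ or $1$. Letting $B$ run over a countable base of closed discs, we find a closed set $E$ with $E(y)=E$ almost everywhere. By closedness, $E\subset E(y)$ for all $y\in\cY$.

Since $g_t$ preserves $\lambda$, the set $E$ is invariant under positive dilations. If $\F=\C$, it is also invariant under rotations. Indeed, as $m\ge2$, the subgroup of $K$ fixing $v_1$ multiplies $\nu$ by arbitrary scalars of modulus one. It thus suffices to prove that $E\ne\{0\}$.

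Put $c=(2m)^{-1/2}$, and fix $\rho>0$ with $2\rho\le r_0$ and $4C\rho<c/96$. For $T>0$, let $\cA_T$ be the set of $y\in\cY$ for which some leaf has jets $j(t)$ along the ray of $y$ satisfying
\begin{equation}\label{eq:AT}
|j(0)|_0\ge c\rho/96,\qquad |j(t)|_t\le2\rho e^{-t}\quad(0\le t\le T).
\end{equation}
These sets are closed and decrease with $T$. We will show that $\lambda(\cA_T)\ge1/(12m)$ for all $T$. Their intersection then has positive measure. At a frame in the intersection, compactness of the set of initial jets gives one leaf satisfying \eqref{eq:AT} for all $T$. This leaf is parallel to the leaf of the frame and distinct from it, so $E\ne\{0\}$.

Fix $T$ and a $K$-orbit in $\cY$, with leaf $L$ and base point $x$. Since $L$ is not isolated, there is a leaf $L'$ whose jet $w=(f,a)$ at $x$ has norm $\varepsilon>0$ as small as we please. We claim that, at a point $x'\in L$ at distance $d$ from $x$ with $\varepsilon e^d\le\rho$, the leaf $L'$ has a jet $j$ with
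\begin{equation}\label{eq:duhamel}
|j-w|_{x'}\le4C(\varepsilon e^d)^2,\qquad |j|_{x'}\le2\varepsilon e^d .
\end{equation}
Indeed, as long as the second inequality holds along the segment from $x$, equations \eqref{eq:ode} and \eqref{eq:growth} bound $|j-w|_{x'}$ by
\[
\int_0^de^{d-s}\,C(2\varepsilon e^s)^2\,ds\le4C(\varepsilon e^d)^2<\varepsilon e^d .
\]
As $|w|_{x'}\le\varepsilon e^d$, the second inequality stays strict, and the claim follows.

On the unit sphere of $T_xL$, the function $|f+a(v)|^2$ is at most $2\varepsilon^2$, and its mean is $|f|^2+|a|^2/m\ge\varepsilon^2/m$. So a proportion at least $1/(4m)$ of the frames $y$ in our $K$-orbit satisfy
\[
|f+a(v_1)|\ge c\varepsilon .
\]
Take such a $y$. Put $S=(\rho/3\varepsilon)^{1/2}$, and suppose that $\varepsilon$ is so small that $S/2\ge e^T$. Let $s\in[S/2,S]$ and $0\le t\le T$. By \eqref{eq:point}, the distance $d$ from $x$ to the base point of $yu_sg_t$ satisfies
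\[
\varepsilon e^d\le2\varepsilon p_0\le3\varepsilon s^2e^{-t}\le\rho e^{-t}.
\]
So \eqref{eq:duhamel} gives the upper bound in \eqref{eq:AT} for the frame $yu_s$. At $t=0$, by \eqref{eq:value}, the $N$-component of $w$ has norm
\[
\bigl|f+s\,a(v_2)+\tfrac12s^2(f+a(v_1))\bigr|\ge\tfrac12c\varepsilon s^2-\varepsilon(1+s)\ge\tfrac14c\varepsilon s^2\ge c\rho/48
\]
when $\varepsilon$ is small enough. The error in \eqref{eq:duhamel} is at most $4C\rho^2<c\rho/96$. This gives the lower bound in \eqref{eq:AT}. Hence $yu_s\in\cA_T$ for all $s\in[S/2,S]$.

We have shown that the maximal function
\[
\sup_{S>0}\frac1S\int_0^S1_{\cA_T}(yu_s)\,ds
\]
exceeds $1/3$ on a proportion at least $1/(4m)$ of every $K$-orbit in $\cY$. It therefore does so on a set of $\lambda$-measure at least $1/(4m)$. By the maximal ergodic inequality, this set has measure at most $3\lambda(\cA_T)$. So $\lambda(\cA_T)\ge1/(12m)$, as required.
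\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix $y_0\in\cY$, with leaf $L$. Every unit tangent vector of $L$ is the vector $v_1$ of a frame in $y_0H$. If $\F=\R$, all these frames give $L$ the same co-orientation $\nu$, and we let $\Omega$ be the component of $\tM\setminus L$ on the side of the half-line in Proposition~\ref{prop:shear}. If $\F=\C$, we let $\Omega=\tM\setminus L$.

Fix $p\in\Omega$. We show that for each $\xi\in\partial L$ there is a unique leaf $L_\xi$ through $p$ which is parallel to $L$ at $\xi$, and that these leaves satisfy the hypotheses of Proposition~\ref{prop:criterion}.

\emph{Existence.} Let $p_t$ be the ray from $p$ to $\xi$. It cannot meet $L$, since it would then lie in $L$. So it stays in $\Omega$, and by (G1) its distance from $L$ tends to zero. For large $t$, write $p_t=\exp_xf$ with $x\in L$, $f\in N_x$ and $|f|<r/2$. Choose $y\in y_0H$ based at $x$ with $\xi(y)=\xi$.

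By Lemma~\ref{lem:stable}(1), the $N$-component of $\Psi(y,z)$ is $z\nu$ plus a $\frac12$-Lipschitz function vanishing at $0$. So it equals $f$ for exactly one $z$ with $|z|\le r$, and this $z$ depends continuously on $(y,f)$. If $\F=\R$, then $z\nu$ and $f$ point to the same side of $L$. Thus $z\in E(y)$ in both cases, by Proposition~\ref{prop:shear}. The corresponding parallel leaf contains $p_t$ and has $\xi$ in its boundary. It therefore contains the whole geodesic through these two points, and in particular $p$.

\emph{Uniqueness.} A leaf through $p$ parallel to $L$ at $\xi$ contains the ray $p_t$. As $t\to\infty$, the point $x$ goes to $\xi$ within bounded distance of a ray. So, for large $t$, the displacement of the leaf is $w_z(y)$ with $|z|\le r$, and its jet at $x$ is $\Psi(y,z)$. The $N$-component of this jet is $f$, which determines $z$, and hence the leaf.

\emph{Continuity.} In the construction above, the same $t$ serves for all nearby $\xi$, and $y$ can locally be chosen continuously in $\xi$. So $T_pL_\xi$ is continuous in $\xi$. If $\F=\R$, co-orient $L_\xi$ by the normal which is close to $\nu$ at $p_t$ for large $t$. This gives a continuous choice of unit normal at $p$.

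\emph{Injectivity.} Suppose that $L_\xi=L_{\xi'}$ with $\xi\ne\xi'$. This leaf and $L$ both contain the geodesic from $\xi'$ to $\xi$. Their tangent hyperplanes are parallel along it, so the angle between them is constant. The angle tends to zero at $\xi$. Hence the two leaves coincide, contrary to $p\notin L$.

Proposition~\ref{prop:criterion}, applied to $\xi\mapsto T_pL_\xi$, shows that $\tM$ has constant curvature at every $p\in\Omega$. By (G1), the set $\Omega$ contains the intersection of $\tM$ with a neighborhood of some point of $\partial\tM$. By (G3), every point of $\tM$ has a translate in $\Omega$. So the curvature is constant at each point of $M$. By Schur's lemma the constant does not depend on the point, and by (G2) it is negative. Hence $\tM$ is homothetic to $\F\mathbb H^{m+1}$. \qed

\end{document}
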